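\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}

\title{Trapped geodesics in $\R^3$ without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Riemannian metric on $\R^3$, Euclidean outside a compact set, whose bounded geodesics form an irrational foliation of an embedded torus. In particular it has no closed geodesic. On a ball with strictly convex boundary the metric can be taken real analytic. We also answer White's question on stationary integral varifolds, in the negative, in the remaining case of codimension two.
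\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
Call a non-constant geodesic of a Riemannian manifold \emph{trapped} if it is defined on all of $\R$ and stays in a compact set. Closed geodesics are trapped. We show that in dimension three, even for a compactly supported change of the Euclidean metric $g_0$, trapping can occur when no geodesic closes up.

\begin{Theorem}\label{Thm:Main}
There are a smooth Riemannian metric on $\R^3$, equal to $g_0$ outside a compact set, and a foliation of an embedded torus $T\subset\R^3$ by dense curves, such that the trapped geodesics are exactly the leaves. In particular there is no closed geodesic. There is also a real analytic metric with this property on a closed $3$-ball with strictly convex boundary.
\end{Theorem}

\begin{Example}
Spherical symmetry rules this out. If $e^{2u(r)}g_0$ has a trapped geodesic, then $re^{u(r)}$ has a critical point, since otherwise all spheres about the origin are strictly convex. The great circles on the critical sphere are closed geodesics. By contrast, the smooth metric of Theorem \ref{Thm:Main} is invariant under rotation about an axis.
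\end{Example}

\subsection{Context}
In the plane there is no such metric. Under curve shortening a large circle either accumulates on a closed geodesic or sweeps out its interior by strictly convex curves \cite{Grayson}, and the second alternative excludes trapping. Bangert and R\"ottgen \cite{BR} constructed metrics with trapped geodesics and no closed geodesic in dimensions $n\ge4$. Their trapped geodesics wind irrationally around a torus in a three-dimensional sphere, which is a level set of a convex function. There is no room for this when $n=3$, and to our knowledge that case has remained open. Theorem \ref{Thm:Main} settles it.

The analogous question for Reeb flows, raised by Hofer, is understood in every dimension. For a contact form on $\R^3$ which is standard at infinity, trapping implies a periodic orbit, by Eliashberg and Hofer \cite{EH}. Geiges, R\"ottgen and Zehmisch \cite{GRZ} showed that this fails on $\R^{2n+1}$ for $n\geq2$. Their flows are not geodesic flows.

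\subsection{Minimal submanifolds}
The motivation in \cite{BR} came from the isoperimetric inequality
\begin{equation}\label{Eq:Iso}
|M|\le c\Bigl(|\pa M|+\int_M|H|\Bigr)
\end{equation}
for $k$-dimensional submanifolds $M$ of a compact Riemannian manifold $N$ with convex boundary. White \cite{White} proved that \eqref{Eq:Iso}, in its form for varifolds, holds for some $c$ unless $N$ contains a non-zero stationary $k$-varifold. In codimension one he showed that such a varifold can be replaced by a closed minimal hypersurface, possibly with a small singular set. He asked whether, in higher codimension, it can be replaced by a stationary \emph{integral} varifold. The examples of \cite{BR} give a negative answer in codimension at least three. The next result includes codimension two.

\begin{Theorem}\label{Thm:White}
Let $1\le k\le n-2$. There is a function $u\in C_c^\infty(\R^n)$ for which $g=e^{2u}g_0$ has the following properties.
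\begin{enumerate}
\item A fixed compact set contains smooth compact minimal $k$-submanifolds $M_j$ with $|M_j|/|\pa M_j|\to\infty$, and supports a non-zero stationary $k$-varifold.
\item Every compactly supported stationary $k$-varifold has density zero at every point. In particular, no non-zero such varifold is rectifiable.
\end{enumerate}
\end{Theorem}

A large ball in this metric has strictly convex boundary. Thus White's question has a positive answer exactly in codimension one.

\subsection{Dynamics of the trapped set}
Conformally Euclidean metrics in dimension three already allow very general trapped sets.

\begin{Theorem}\label{Thm:Shift}
Let $\Omega\subset\{a,b\}^{\Z}$ be a non-empty closed shift-invariant set. There is $u\in C_c^\infty(\R^3)$ such that the geodesic flow of $e^{2u}g_0$ on its trapped unit vectors consists of a suspension of $\Omega$, with continuous roof function, and a disjoint time-reversed copy of it.
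\end{Theorem}

\begin{Corollary}\label{Cor:Entropy}
There is a conformally Euclidean metric on $\R^3$, equal to $g_0$ outside a compact set, whose trapped set has positive topological entropy and which has no closed geodesic.
\end{Corollary}

All of our trapped sets have Liouville measure zero, and analyticity is claimed only in Theorem \ref{Thm:Main}.

\subsection{About the proofs}
As in \cite{BR,GRZ}, closed orbits are excluded by a quantity which is monotone along the flow. Ours is the classical virial quantity $g(X,\dot\gamma)$, where $X(x)=x$ is the dilation field. It is monotone whenever $\LL_Xg\ge0$. We do not ask that $X$ be a gradient, so the set where $\LL_Xg$ degenerates need not lie in a convex surface.

For Theorem \ref{Thm:Main} we prescribe the radial derivative of the dual metric as a sum of three squares which degenerates along a torus of revolution. We then choose the constant of integration so that the null covectors form an invariant set. For the other two theorems the metric is conformal to $g_0$, and $\LL_Xg\geq 0$ is a degenerate form of Herglotz's condition \cite{Herglotz}. It can be made to degenerate along any closed subset of the unit sphere. We take that subset to be a thin union of hyperbolic geodesics, or a rotated copy of one.

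\subsection{Organization of the paper}
Section \ref{Sec:Expanding} records the consequences of the inequality $\LL_Xg\ge0$. Section \ref{Sec:Torus} constructs the invariant torus and proves Theorem \ref{Thm:Main}. Section \ref{Sec:Conformal} treats conformal metrics and ends with the proofs of the remaining results.

\section{Restrictions from an expanding vector field}\label{Sec:Expanding}
In this section $g$ is a metric on $\R^n$, or on a closed ball about the origin, with $\LL_Xg\ge0$. Call a geodesic $\gamma$ \emph{null} if $(\LL_Xg)(\dot\gamma,\dot\gamma)\equiv0$.

\begin{Lemma}\label{Lem:Null}
Suppose that $g(X,\dot\gamma)\equiv0$ for every trapped null geodesic $\gamma$. Then every trapped geodesic is null.
\end{Lemma}

\begin{proof}
Let $\gamma$ be trapped and put $f=g(X,\dot\gamma)$. Then
\[
\dot f=g(\nabla_{\dot\gamma}X,\dot\gamma)=\tfrac12(\LL_Xg)(\dot\gamma,\dot\gamma)\ge0 .
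\]
Since $f$ is bounded, it has limits $f_\pm$ at $\pm\infty$. Choose $s_j\to\pm\infty$ so that the translates $\gamma(\cdot+s_j)$ converge to a geodesic $\gamma_\pm$. This geodesic is trapped and satisfies $g(X,\dot\gamma_\pm)\equiv f_\pm$. It is therefore null, and the hypothesis gives $f_\pm=0$. Hence $f\equiv0$ and $\gamma$ is null.
\end{proof}

For $g=e^{2u}g_0$ we have
\begin{equation}\label{Eq:Psi}
\LL_Xg=2\Psi g,\qquad \Psi=1+Xu .
\end{equation}

\begin{Lemma}\label{Lem:Support}
Let $g=e^{2u}g_0$ on $\R^n$, with $\Psi\ge0$. Every compactly supported stationary $k$-varifold $V$ is supported in $\{\Psi=0\}$.
\end{Lemma}

\begin{proof}
By \eqref{Eq:Psi}, the divergence of $X$ along any $k$-plane is $k\Psi$. Cutting off $X$ outside a neighborhood of the support of $V$, we get $0=\delta V(X)=k\int\Psi\,d\|V\|$.
\end{proof}

\section{An invariant torus}\label{Sec:Torus}
In this section we work with the dual metric, regarded as a fiberwise quadratic function on $T^*\R^3$. Its Hamiltonian flow is the geodesic flow, up to a constant change of speed.

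\subsection{The local model}
Off the vertical axis we use the real analytic coordinates
\[
t=\log|x|,\qquad \theta=3x_3/|x|\in(-3,3),\qquad \phi\in\R/2\pi\Z,
\]
where $\phi$ is longitude. Thus $X=\pa_t$. Let $(\tau,p,\mu)$ be the momenta dual to $(t,\theta,\phi)$, and put
\[
\rho=t^2+\theta^2-1,\qquad T=\{\rho=0\},\qquad Q=\{|t|\le2,\ |\theta|\le2\}.
\]
Then $T$ is an embedded torus of revolution in the interior of $Q$. Consider the quadratic form
\[
S(t)=\tau^2+(p-t\mu)^2+(t^2+\theta^2-1)^2\mu^2 .
\]
It is positive definite off $T$. Along $T$ its kernel is the line spanned by the section
\[
\Gamma=\{\rho=0,\ \tau=0,\ p=t,\ \mu=1\}.
\]
For constants $A,c,N$ define
\begin{equation}\label{Eq:H}
H=N\tau^2+\tau\bigl(D(\theta)p-2A\theta\mu\bigr)+A(p^2+\theta^2\mu^2)+B(\theta)p\mu+c\mu^2-\int_0^tS(s)\,ds,
\end{equation}
where
\[
B(\theta)=\tfrac13(1-\theta^2)+\tfrac8{15}(1-\theta^2)^2,\qquad
D(\theta)=\theta\bigl(\tfrac23-\tfrac8{15}(1-\theta^2)\bigr).
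\]
By construction $\pa_tH=-S$ and $\pa_\phi H=0$.

\begin{Lemma}\label{Lem:Invariant}
The torus $\Gamma$ is invariant under the Hamiltonian flow of $H$. On it
\[
\dot\theta=\omega t,\qquad \dot t=-\omega\theta,\qquad\text{where}\quad \omega=2A-\tfrac23t+\tfrac8{15}t^3 .
\]
\end{Lemma}

\begin{proof}
On $\Gamma$ we have $\dot\tau=-\pa_tH=S=0$ and $\dot\mu=0$. For $\tau=0$ and $\mu=1$,
\[
H=A(p^2+\theta^2)+B(\theta)p+c-\bigl(p^2t-pt^2+\tfrac13t^3\bigr)-\int_0^t(s^2+\theta^2-1)^2\,ds .
\]
We differentiate and then substitute $p=t$ and $1-\theta^2=t^2$. On $\Gamma$,
\[
B=\tfrac13t^2+\tfrac8{15}t^4,\qquad B'=-\theta\bigl(\tfrac23+\tfrac{32}{15}t^2\bigr),\qquad \int_0^t4\theta(s^2-t^2)\,ds=-\tfrac83\theta t^3 .
\]
Hence
\begin{align*}
\dot\theta&=\pa_pH=2At+B-t^2=\omega t,\\
-\dot p&=\pa_\theta H=2A\theta+B't+\tfrac83\theta t^3=\omega\theta,\\
\dot t&=\pa_\tau H=Dt-2A\theta=-\omega\theta .
\end{align*}
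It follows that $\dot p=\dot t$ and $\dot\rho=2t\dot t+2\theta\dot\theta=0$ on $\Gamma$. So the Hamiltonian vector field is tangent to $\Gamma$.
\end{proof}

\begin{Lemma}\label{Lem:Constants}
The constants can be chosen so that $H$ is positive definite over $Q$ and every orbit in $\Gamma$ is dense in $\Gamma$.
\end{Lemma}

\begin{proof}
Over $Q$ the form $Bp\mu-\int_0^tS$ is bounded in absolute value by $C(\tau^2+p^2+\mu^2)$, with $C$ independent of $A,c,N$. Fix $A>C+1$. Then $\omega>0$ on $T$, so $(\theta,t)$ runs periodically around the unit circle, with a period $P$ independent of $c$ and $N$.

On $\Gamma$, the velocity $\dot\phi=\pa_\mu H$ is the sum of $2c$ and a function of $(\theta,t)$ independent of $c$ and $N$. Thus $\phi$ advances by $2cP+\mathrm{const}$ in one period. Choose $c>C+1$ so that this is an irrational multiple of $2\pi$. All orbits in $\Gamma$ are then dense. Finally take $N$ large enough to absorb the terms $\tau(Dp-2A\theta\mu)$, which makes $H$ positive definite.
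\end{proof}

\subsection{Extension to $\R^3$}

\begin{Lemma}\label{Lem:Extension}
There is a smooth metric $g$ on $\R^3$, equal to $g_0$ outside a compact set, whose dual is a constant multiple of $H$ near $T$, and for which $\LL_Xg$ is positive definite off $T$.
\end{Lemma}

\begin{proof}
Identify $\R^3-\{0\}$ with $\R\times S^2$. The dual Euclidean metric $H_0$ satisfies $\pa_tH_0=-2H_0$. Let $\chi(\theta)\in[0,1]$ be equal to $1$ for $|\theta|\le\frac32$ and supported in $|\theta|<2$. On the shell $|t|\le2$ put
\[
H_1=\chi H+(1-\chi)H_0 .
\]
This is a smooth positive definite form, also along the axis, and $-\pa_tH_1=\chi S+2(1-\chi)H_0$ is positive definite off $T$.

Choose $\epsilon>0$ with $\epsilon H_0<H_1<\epsilon^{-1}H_0$ on the shell. Let $\lambda(t)\in[0,1]$ be equal to $1$ for $|t|\le\frac32$, supported in $|t|<2$, and satisfy $t\lambda'(t)\le0$. Set
\[
H_2=\lambda H_1+(1-\lambda)\epsilon^{\pm1}H_0\qquad\text{for }\pm t\ge0 .
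\]
Then
\[
-\pa_tH_2=-\lambda\,\pa_tH_1+2(1-\lambda)\epsilon^{\pm1}H_0-\lambda'\bigl(H_1-\epsilon^{\pm1}H_0\bigr).
\]
Each term is non-negative, and the sum of the first two is positive definite off $T$.

Let $g$ be the metric dual to $\epsilon^{-1}H_2$. It equals $g_0$ for $t\ge2$. For $t\le-2$ it is a constant multiple of $g_0$, so it extends over the origin with $\LL_Xg=2g$ there. Elsewhere, $\LL_Xg$ corresponds to $-\epsilon^{-1}\pa_tH_2$ under the identification of vectors with covectors. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main}}
Let $g$ be as in Lemma \ref{Lem:Extension}. By Lemmas \ref{Lem:Invariant} and \ref{Lem:Constants}, the orbits in $\Gamma$ project to a foliation of $T$ by dense geodesics. A non-zero vector $v$ satisfies $(\LL_Xg)(v,v)=0$ exactly when its dual covector is a multiple of a covector in $\Gamma$. For such $v$ we have $g(X,v)=0$, because $\tau=0$ on $\Gamma$. The null geodesics are therefore the leaves, and Lemma \ref{Lem:Null} shows that there are no other trapped geodesics.

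For the analytic statement, let $\mathbb B$ be a closed ball about the origin so large that $g=g_0$ near its boundary, and let $d$ be the distance to $T$. Over $Q$ we have $S\ge c_1\rho^2(\tau^2+p^2+\mu^2)$ for some $c_1>0$, and $\rho$ vanishes transversally along $T$. By compactness there is $c_2>0$ with
\begin{equation}\label{Eq:Lower}
\LL_Xg\ge c_2\,d^2g_0\qquad\text{on }\mathbb B .
\end{equation}

Let $\II$ be the sheaf of real analytic functions vanishing on the compact analytic submanifold $T$. It is coherent, and so is $\II^3$. Cartan's Theorems A and B \cite{Cartan} state that a coherent real analytic sheaf on $\R^3$ is generated by its global sections and has no higher cohomology. Since $g$ is analytic near $T$, Theorem B gives an analytic symmetric tensor $g_1$ on $\R^3$ such that the coefficients of $g-g_1$ lie in $\II^3$ near $T$. Theorem A gives global sections $q_1,\dots,q_l$ of $\II^3$ which generate it at every point of $\mathbb B$. Using a partition of unity, write
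\[
g=g_1+\sum_jq_jk_j\qquad\text{on }\mathbb B,
\]
with smooth symmetric tensors $k_j$.

Replace each $k_j$ by a polynomial tensor within $C^1$-distance $\delta$, and call the resulting analytic tensor $g'$. Then $g'-g=O(\delta d^3)$, with first derivatives $O(\delta d^2)$. For small $\delta$, $g'$ is a metric with strictly convex boundary, and \eqref{Eq:Lower} shows that $\LL_Xg'$ is positive definite off $T$. Along $T$ the metrics $g$ and $g'$ have the same $1$-jet. Hence the leaves are still geodesics, and $\LL_Xg'=\LL_Xg$ along $T$. The first paragraph now applies to $g'$. \qed

\section{Conformally Euclidean metrics}\label{Sec:Conformal}
In this section we prove Theorems \ref{Thm:White} and \ref{Thm:Shift}. We write $\sigma$ for the round metric on the unit sphere $S^{n-1}$. We use repeatedly that a $k$-submanifold is minimal for $e^{2u}h$ exactly when its mean curvature vector for $h$, taken as a trace, satisfies
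\begin{equation}\label{Eq:Conformal}
\vec H=k\,(\nabla u)^\perp .
\end{equation}

\subsection{Prescribing the degenerate set}

\begin{Lemma}\label{Lem:Herglotz}
Let $Z\subset S^{n-1}$ be closed and let $\varphi\in C^\infty(S^{n-1})$. There is $u\in C_c^\infty(\R^n)$ with $u|_{S^{n-1}}=\varphi$ such that $\Psi=1+Xu$ is non-negative and vanishes exactly on $Z$. A submanifold of $S^{n-1}$ contained in $Z$ is minimal for $e^{2u}g_0$ if and only if it is minimal in $(S^{n-1},e^{2\varphi}\sigma)$.
\end{Lemma}

\begin{proof}
Write points of $\R^n-\{0\}$ as $e^ty$, with $y\in S^{n-1}$. Choose a smooth function $\psi\ge0$ on the sphere with zero set $Z$, and a cut-off function $\chi(t)\in[0,1]$ supported in $(-1,1)$ with $\chi(0)=1$. Put
\[
F=\chi(t)\bigl(t^2+\psi(y)\bigr)+1-\chi(t),
\]
\[
A_+=-\varphi-\int_0^1(F-1)\,dt,\qquad A_-=\varphi-\int_{-1}^0(F-1)\,dt .
\]
Let $\beta\ge0$ be smooth with compact support in $(1,\infty)$, with integral $1$, and with $\sup\beta\cdot\sup|A_\pm|<1$. Define
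\[
\Psi=F+\beta(t)A_+(y)+\beta(-t)A_-(y),\qquad u=\varphi(y)+\int_0^t(\Psi-1)\,ds .
\]
Then $\Psi\ge0$, with equality exactly when $t=0$ and $y\in Z$. By the choice of $A_\pm$, the function $u$ vanishes for large $|t|$.

Let $L\subset Z$ be a $k$-submanifold. Its Euclidean mean curvature vector is $\vec H_\sigma-kX$, where $\vec H_\sigma$ is its mean curvature vector in the round sphere. Along $Z$ we have $Xu=-1$, so $(\nabla u)^\perp=(\nabla\varphi)^\perp-X$. The radial parts of \eqref{Eq:Conformal} cancel, and what remains is the equation $\vec H_\sigma=k(\nabla\varphi)^\perp$.
\end{proof}

\subsection{A minimal lamination}
Give the complement of three points in $\C$ its complete hyperbolic metric $\lambda|dz|$. This four-punctured sphere carries a non-empty compact geodesic lamination $\Lambda$ without closed leaves, for instance the stable lamination of a pseudo-Anosov map. Like every geodesic lamination on a hyperbolic surface of finite area, $\Lambda$ meets short transversals in totally disconnected sets and is locally a product; see \cite{CB,PH}. After a translation we may assume $\Lambda\subset\{\operatorname{Im}z>0\}$.

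Fix $1\le k\le n-2$. In $\R^{n-1}=\R\times\R^k\times\R^{n-k-2}$ consider
\[
Z=\bigl\{(a,y,0)\colon a+i|y|\in\Lambda\bigr\}.
\]
Its \emph{leaves} are the connected components of the manifolds $\ell\times S^{k-1}$ obtained by rotating leaves $\ell$ of $\Lambda$. Near $Z$ define a function $v(a,y,y')$, independent of $y'$, by
\begin{equation}\label{Eq:v}
e^{kv}\,|y|^{k-1}=\lambda(a+i|y|).
\end{equation}

\begin{Lemma}\label{Lem:Leaves}
The leaves of $Z$ are minimal for $e^{2v}g_0$. The part of $Z$ over a leaf segment of $\Lambda$ of hyperbolic length $s$ has volume $|S^{k-1}|\,s$.
\end{Lemma}

\begin{proof}
Let $\nu$ be a Euclidean unit normal of $\ell$, and let $\kappa\nu$ be its curvature vector. Since $\ell$ is a hyperbolic geodesic, $\kappa=\pa_\nu\log\lambda$. The rotated manifold has Euclidean mean curvature vector
\[
\bigl(\kappa-(k-1)\pa_\nu\log|y|\bigr)\nu=k(\pa_\nu v)\,\nu=k(\nabla v)^\perp ,
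\]
so it is minimal by \eqref{Eq:Conformal}. The volume formula follows directly from \eqref{Eq:v}.
\end{proof}

By stereographic projection we regard $Z$ as a subset of $S^{n-1}$. Choose $\varphi$ so that $e^{2\varphi}\sigma$ corresponds to $e^{2v}g_0$ near $Z$. Let $g=e^{2u}g_0$ be the metric on $\R^n$ given by Lemma \ref{Lem:Herglotz}. The leaves of $Z$ are minimal for $g$ and have infinite volume.

We use two standard facts about a $k$-varifold $V$ which is stationary in an open subset $U$ of a Riemannian manifold \cite{Allard,Simon}.
\begin{enumerate}
\item[(M)] The density $\Theta(V,x)$ exists at each $x\in U$, and $\|V\|(U)\ge c\,\Theta(V,x)$ for a constant $c>0$ which depends only on $U$, $x$ and the metric. This follows from the monotonicity formula.
\item[(C)] If $V$ is supported in a connected smooth $k$-submanifold which is closed in $U$, then $V$ is a constant multiple of that submanifold. This is the constancy theorem.
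\end{enumerate}

\begin{Lemma}\label{Lem:Density}
If a stationary $k$-varifold $V$ in $(\R^n,g)$ is supported in $Z$, then $\Theta(V,x)=0$ for every $x$.
\end{Lemma}

\begin{proof}
Cover $Z$ by open sets $U\subset\R^n$ with $Z\cap U\cong C\times\Delta$. Here $C$ is compact, metrizable and totally disconnected, $\Delta$ is an open $k$-disk, and each \emph{plaque} $\{c\}\times\Delta$ is an open piece of a leaf.

Let $C'\subset C$ be open and closed, and put $E=C'\times\Delta$. The restriction $V|_E$ is stationary in $U$. Indeed, given a vector field $Y$ with compact support in $U$, choose a smooth function $\zeta$ equal to $1$ near $E\cap\operatorname{supp}Y$ and to $0$ near $(Z-E)\cap\operatorname{supp}Y$. Then $\delta(V|_E)(Y)=\delta V(\zeta Y)=0$.

Each plaque $\Pi$ is a decreasing intersection of such sets $E_j$. By dominated convergence $V|_\Pi$ is stationary in $U$, so (C) gives $V|_\Pi=m(\Pi)\,\Pi$ for a constant $m(\Pi)\geq0$. Two plaques which meet do so in an open subset of a leaf, and hence have the same constant. Thus $m$ is constant along each leaf. The leaves have infinite volume and $V$ has finite mass, so $m=0$.

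Now let $x\in\Pi$. The varifolds $V|_{E_j}$ agree with $V$ near $x$, so (M) gives
\[
c\,\Theta(V,x)\le\|V\|(E_j)\longrightarrow\|V\|(\Pi)=0 . \qedhere
\]
\end{proof}

\subsection{Thin sets of geodesics}
Let $G$ be a Fuchsian Schottky group in the unit disk with generators $a,b$. We take the four isometric circles to be disjoint, with the pair belonging to $a$ not separating the pair belonging to $b$. The quotient $P$ is then a hyperbolic sphere with three funnels.

For $s\in\{a^{\pm1},b^{\pm1}\}$, let $D_s$ be the disk bounded by the isometric circle of $s^{-1}$, so that $s$ maps the exterior of $D_{s^{-1}}$ into $D_s$. We take the disks so small that $|s'|<\frac1{10}$ on the three disks other than $D_{s^{-1}}$. For every $j$, the limit set $L$ is then covered by $4\cdot3^{j-1}$ sets of diameter $O(10^{-j})$. Hence $L\times L$ is covered by $O(9^j)$ sets of diameter $O(10^{-j})$, and its one-dimensional Hausdorff measure is zero.

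\begin{Lemma}\label{Lem:Thin}
Let $K$ be a compact set of unit vectors of $P$, invariant under the geodesic flow and under reversal. Every geodesic of $P$ which is contained in the projection of $K$ is the projection of an orbit in $K$.
\end{Lemma}

\begin{proof}
Lift everything to the disk. The geodesics coming from $K$ have both endpoints in $L$. Suppose that a geodesic $\gamma$ lies in their union but is not one of them. Then each point of $\gamma$ is a transverse crossing of $\gamma$ with a geodesic whose endpoints form a point of $L\times L$. The crossing point is a smooth function of the pair of endpoints, defined on an open subset of $S^1\times S^1$. The crossing points therefore form a set of length zero, and cannot fill $\gamma$.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem \ref{Thm:White}]
Use the metric constructed after Lemma \ref{Lem:Leaves}. Let $M_j\subset Z$ lie over a segment of length $j$ in a leaf of $\Lambda$. It is a smooth compact minimal submanifold of volume $|S^{k-1}|\,j$, and $|\pa M_j|$ is bounded independently of $j$. The varifolds $M_j/|M_j|$ have mass one and first variation tending to zero, so a subsequence converges to a stationary varifold of mass one. This proves (1).

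A compactly supported stationary $k$-varifold is supported in $Z$ by Lemma \ref{Lem:Support}, and so has density zero everywhere by Lemma \ref{Lem:Density}. A rectifiable varifold has positive density at almost every point for its mass measure. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Shift}]
Record the sides of the fundamental domain of $G$ which a geodesic crosses. This identifies the flow on the trapped unit vectors of $P$ with a suspension of the shift on bi-infinite reduced words in $a^{\pm1},b^{\pm1}$. Let $K$ consist of the orbits coded by $\Omega$, together with their reverses. The reverses are coded by words in $a^{-1},b^{-1}$, so the two parts are disjoint. Let $Z\subset P$ be the projection of $K$.

Since $P$ has genus zero, it embeds conformally in $S^2$, by Koebe's theorem. Choose $\varphi$ so that $e^{2\varphi}\sigma$ is the hyperbolic metric near $Z$, and apply Lemma \ref{Lem:Herglotz}. The orbits in $K$ are trapped geodesics of $g=e^{2u}g_0$.

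Conversely, by \eqref{Eq:Psi} a null geodesic lies in $Z\subset S^2$, so it is orthogonal to $X$. Lemma \ref{Lem:Null} then shows that every trapped geodesic lies in $Z$. It is a geodesic of $P$ by Lemma \ref{Lem:Herglotz}, and it comes from $K$ by Lemma \ref{Lem:Thin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Entropy}]
Hahn and Katznelson \cite{HK} constructed a minimal subshift on two symbols with positive topological entropy. It has no periodic point, and its suspensions have positive entropy. Apply Theorem \ref{Thm:Shift}.
\end{proof}

\end{document}
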